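# Crystallization for the Lennard-Jones potential in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triangular lattice minimizes the 12–6 Lennard-Jones energy per particle among all planar configurations. It is the only periodic ground state, and in a minimizing $N$-particle cluster all but $O(\sqrt N)$ particles have a nearly perfect triangular environment. Crystallization holds more generally for $c_1r^{-\alpha}-c_2r^{-\beta}$ whenever $\alpha\ge12$ and $2<\beta\le6$. The main step localizes the infinite-range attraction to Voronoi cells, with no loss at the lattice. The only numerical inputs are a few values of elementary functions and rapidly convergent series.

## 1. Introduction

### Previous results

Côte, Courtès, Ferriere, Godard-Cadillac and Privat [1] study the structures formed by magnetic colloids. For aligned chains their energy reduces to the pair potential $c_1r^{-\alpha}-c_2r^{-\beta}$, and for large $\alpha$ they prove quantitative convergence of minimizers to an equally spaced chain. This refines the one-dimensional theorems of Ventevogel [2] and Gardner–Radin [3].

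The corresponding statement in the plane, above all for $(\alpha,\beta)=(12,6)$, is a basic case of the crystallization conjecture [4]. The case $\beta=3$ arises from the model of [1] when the particles form a monolayer and their moments follow a rapidly rotating in-plane field. The dipolar interaction then averages to $-\frac12r^{-3}$; see [5].

The best previous planar results are the following.

- Heitmann–Radin [6] and Radin [7] proved crystallization for particular finite-range potentials.
- Theil [8] proved it for potentials with a sufficiently stiff, narrow well and a sufficiently weak tail. His theorem is perturbative and does not cover the 12–6 potential.
- For the 12–6 potential, Bétermin [9] and Luo–Wei [10] proved that the triangular lattice is optimal *among lattices*.
- In 2026, universal optimality of the triangular lattice was proved by OpenAI (see [11]), and Coulomb crystallization was established in [12]. These results concern purely repulsive interactions at prescribed density. They give lower bounds for sums of positive kernels, whereas an attractive tail requires a sharp upper bound.

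To our knowledge, the planar 12–6 problem over all configurations has remained open. Our proof uses none of these theorems.

### New results

Let $\omega=e^{i\pi/3}$, $\Lambda=\mathbb Z+\mathbb Z\omega$ and $\zeta_s=\frac16\sum_{v\in\Lambda\setminus0}|v|^{-s}$. After rescaling length and energy, any potential $c_1r^{-\alpha}-c_2r^{-\beta}$ with $c_1,c_2>0$ becomes
$$V(r)=\frac{r^{-\alpha}}{\alpha\zeta_\alpha}-\frac{r^{-\beta}}{\beta\zeta_\beta}.$$
The energy per particle of $\Lambda$ is $e_*=3/\alpha-3/\beta$. **Throughout, $\alpha\ge12$ and $2<\beta\le6$.**

For a finite set $X\subset\mathbb R^2$ let $E(X)=\frac12\sum_{x\in X}\sum_{y\in X\setminus x}V(|x-y|)$. If $X$ is periodic under an arbitrary rank-two lattice, we use the same formula with $x$ running over one period.

**Theorem 1.** *Let $X$ be periodic with $N$ points per period, and let $r_e$ be the edge lengths in one period of a Delaunay triangulation of $X$. Then*
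$$E(X)\ge Ne_*+10^{-4}\sum_e\min\{1,(\log r_e)^2\}.$$
*In particular $E(X)\ge Ne_*$, with equality if and only if $X$ is congruent to $\Lambda$.*

Call $x\in X$ *$(R,\eta)$-crystalline* if, for some rotation $O$, there is an injection of $x+O(\Lambda\cap B_{R+1})$ into $X$ which moves each point by less than $\eta$ and whose image contains $X\cap B_R(x)$.

**Theorem 2.** *Let $E_N$ be the infimum of $E$ over $N$-point sets.*

*(a) $E_N/N\to e_*$. If $\beta>3$, then $c\sqrt N\le E_N-Ne_*\le C\sqrt N$ with constants $c,C>0$.*

*(b) For all $R,\eta>0$ there is $C_{R,\eta}$ such that, in every $N$-point set $X$, all but at most $C_{R,\eta}(E(X)-Ne_*)$ points are $(R,\eta)$-crystalline.*

Consequently, suitable translates and rotations of any sequence of minimizers converge locally to $\Lambda$. For $r^{-12}-2r^{-6}$, the ground state energy per particle is $-3\zeta_6^2/\zeta_{12}\approx-3.382$, at spacing $(\zeta_{12}/\zeta_6)^{1/6}\approx0.990$.

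### Method

The kernel $r^{-\beta}$ is a positive mixture of Yukawa kernels. Neumann bracketing bounds a Yukawa energy from above by a sum over pieces of Voronoi cells. For $\Lambda$ the cuts are mirror lines, so nothing is lost.

Bracketing is classical. Combining cell inequalities with an Euler-type count goes back to L. Fejes Tóth; see also [13]. Section 5 follows Theil's idea of resumming long bonds into short ones.

## 2. Two inequalities

Fix a periodic set $X$ and a periodic Delaunay triangulation. Counting angles shows that one period contains $2N$ triangles and $3N$ edges. Put $S_s=\frac12\sum_x\sum_{y\ne x}|x-y|^{-s}$, with $x$ running over one period.

**Proposition A.** $\displaystyle \frac1\beta\Big(\frac{S_\beta}{\zeta_\beta}-3N\Big)\le\sum_e\frac{r_e^{-11}-1}{11}.$

**Proposition B.** $\displaystyle \frac1\alpha\Big(\frac{S_\alpha}{\zeta_\alpha}-3N\Big)\ge\sum_e\Big[\frac{r_e^{-11}-1}{11}+10^{-4}\min\{1,(\log r_e)^2\}\Big].$

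Subtracting gives Theorem 1, since a triangulation with all edges of length one has vertex set congruent to $\Lambda$. Proposition A alone shows that $\Lambda$ is also the unique periodic ground state of hard discs of diameter one with attraction $-r^{-\beta}$.

## 3. Localizing the attraction

### 3.1 A local functional

Let $I_n,K_n$ be the modified Bessel functions and let $b=K_1/I_1$. The Wronskian identities read
$$z(I_0K_1+I_1K_0)=1,\qquad b'(z)=-\frac1{zI_1(z)^2}.$$
For $\kappa>0$ let $k(\rho)=K_0(\kappa\rho)$, so that $(-\Delta+\kappa^2)k=2\pi\delta_0$.

A *fan* is a region $\Omega=\{\theta\in\Theta,\ \rho\le R(\theta)\}$ in polar coordinates, where $\Theta$ is an interval. For $w$ Lipschitz on $\Omega$, put $u=k+w$ and
$$Q_\kappa(\Omega,w)=\lim_{\eta\to0}\Big[|\Theta|\big(k(\eta)+2w(0)\big)-\int_{\Omega\setminus B_\eta}\big(|\nabla u|^2+\kappa^2u^2\big)\Big].\tag{1}$$
This is additive under subdivision of $\Theta$. Integrating by parts on each ray, with $z=\kappa R(\theta)$, gives
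$$Q_\kappa=\int_\Theta zK_1(z)\big(K_0(z)+2w(R(\theta),\theta)\big)\,d\theta-\int_\Omega\big(|\nabla w|^2+\kappa^2w^2\big).\tag{2}$$
The function $w_*=b(z)I_0(\kappa\rho)$ solves the radial equation and satisfies $R\,\partial_\rho w_*(R)=zK_1(z)$. Completing the square on each ray and using the first Wronskian identity yields
$$Q_\kappa=\int_\Theta b(z)\,d\theta-D_\kappa,\tag{3}$$
where
$$D_\kappa(\Omega,w)=\int_\Omega\Big[(\partial_\rho(w-w_*))^2+\kappa^2(w-w_*)^2+\rho^{-2}(\partial_\theta w)^2\Big]\ge0 .$$

Let $T(d,\varphi)$ be the right triangle given by $\Theta=[0,\varphi]$ and $R=d/\cos\theta$. The constant $C_\beta=\int_0^\infty z^{\beta-1}b(z)\,dz$ is finite because $\beta>2$. Define
$$J(\varphi)=\int_0^\varphi\cos^\beta\theta\,d\theta,\qquad G(\varphi)=\frac1{C_\beta}\int_0^\infty\kappa^{\beta-1}\inf_wD_\kappa(T(1,\varphi),w)\,d\kappa,$$
and $H=J-G$. By (3) and scaling,
$$\int_0^\infty\kappa^{\beta-1}\sup_wQ_\kappa(T(d,\varphi),w)\,d\kappa=C_\beta d^{-\beta}H(\varphi).\tag{4}$$
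Taking $w=0$ in (2) shows that $H>0$. Restricting $w$ to a smaller triangle shows that $G$ is nondecreasing.

Put $\varphi_0=\pi/6$ and $T_0=T(1,\varphi_0)$. Let
$$u^0=\sum_{v\in2\Lambda}K_0(\kappa|\cdot-v|)=k+w^0 .$$
The sides of $T_0$ lie on mirror lines of $2\Lambda$, so $\partial_nu^0=0$ on them. Thus $w^0$ is a critical point of the concave functional (2), and hence **$w^0$ maximizes $Q_\kappa(T_0,\cdot)$**. Moreover $G(\varphi_0)>0$, because $D_\kappa(T_0,w^0)=0$ would force $w_*$ to be independent of $\theta$. Set
$$m(\varphi)=\frac{H(\varphi)}{H(\varphi_0)},\qquad g(\varphi)=\frac{G(\varphi)}{G(\varphi_0)},\qquad\varepsilon=\frac{G(\varphi_0)}{H(\varphi_0)}.$$

### 3.2 Reduction to Delaunay edges

To each side of a Delaunay triangle attach the number $\varphi=\pi/2-(\text{opposite angle})$. The three numbers of a triangle sum to $3\varphi_0$.

Each edge $e$ receives two numbers $\varphi,\varphi'$, and $\varphi+\varphi'\ge0$ by the Delaunay property. Seen from an endpoint of $e$, the dual Voronoi edge bounds, up to reflection, the fan $\Theta=[-\varphi',\varphi]$, $R=r_e/(2\cos\theta)$. Call $e$ *regular* if $\varphi,\varphi'>0$, and put
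$$m_e=\frac{m(\varphi)+m(\varphi')}2\quad(e\text{ regular}),\qquad m_e=\frac{J(\varphi+\varphi')}{2H(\varphi_0)}\quad(\text{otherwise}).$$

**Lemma 3.** $S_\beta/\zeta_\beta\le\sum_em_er_e^{-\beta}$.

*Proof.* Let $u=\sum_{y\in X}K_0(\kappa|\cdot-y|)$. On the Voronoi cell $\Omega_x$, with origin at $x$, write $u=k+w_x$. Apply Green's formula in (1) and sum over one period. The terms on cell boundaries cancel, and the small circle about $x$ contributes $2\pi(k(\eta)+w_x(0))+o(1)$ to the integral. Hence
$$2\pi\sum_x\sum_{y\ne x}K_0(\kappa|x-y|)=\sum_xQ_\kappa(\Omega_x,w_x).$$
Integrate against $\kappa^{\beta-1}d\kappa$. The left side becomes a positive constant times $S_\beta$.

On the right, split each cell into the fans of its edges. For a regular edge, split the fan into two right triangles and use (4). For any other edge, drop $D_\kappa$ in (3). In this case $\Theta$ lies on one side of $0$, so $\int_\Theta\cos^\beta\le J(\varphi+\varphi')$.

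We obtain $S_\beta\le c\sum_e m_er_e^{-\beta}$ with $c$ depending only on $\beta$. For $X=\Lambda$ every step is an equality, so $c=\zeta_\beta$. ∎

We do not know $G$ explicitly. The next three lemmas show that it is small at $\varphi_0$ and cannot bend downwards quickly there.

**Lemma 4.** *Let $R_*^2=2\sqrt3/\pi$. Then $H(\varphi_0)\ge\varphi_0R_*^{-\beta}$.*

*Proof.* We use Weinberger's comparison argument [14]. The circular sector $S$ of radius $R_*$ and angle $\varphi_0$ has the same area as $T_0$. Let $u=k+b(\kappa R_*)I_0(\kappa\rho)$ for $\rho\le R_*$, extend it continuously by a constant, and put $w=u-k$.

Since $b$ decreases, $u$ is positive and nonincreasing. So $|\nabla u|^2+\kappa^2u^2$ is at least $\kappa^2u(R_*)^2$ on $S$, and equals this value on $T_0\setminus S$. By (1) and (3),
$$Q_\kappa(T_0,w)\ge Q_\kappa(S,w)=\varphi_0b(\kappa R_*).$$
Now apply (4). ∎

**Lemma 5.** *$\partial_\theta w^0\le0$ on $T_0$.*

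*Proof.* Use Cartesian coordinates $(x,y)$ and let $W=((u^0_x)_+,(u^0_y)_+)$. This field vanishes near the origin: there $k'$ dominates, since $x\ge\rho\cos\varphi_0$ and $w^0_y=O(y)$.

On each side of $T_0$, $\nabla u^0$ is a multiple of a tangent vector with nonnegative components. Hence $W$ is also tangent. Differentiating the Neumann condition along the side gives $W\cdot\partial_n\nabla u^0=0$. Testing $(-\Delta+\kappa^2)\nabla u^0=0$ against $W$ therefore gives $\int(|\nabla W|^2+\kappa^2|W|^2)=0$. In particular $u^0_y\le0$.

The smooth function $\partial_\theta w^0=xu^0_y-yu^0_x$ is annihilated by $-\Delta+\kappa^2$. It vanishes on the two radial sides and equals $u_y^0\le0$ on $x=1$. The maximum principle finishes the proof. ∎

**Lemma 6.** *There is a smooth function $L\le\log g$ on $[\pi/12,\pi/3]$ such that*
$$L(\varphi_0)=0,\qquad\sigma:=L'(\varphi_0)\in[0,16],\qquad -L''\le\Xi(\varphi):=\frac5{\sin^2\varphi}+\frac7{\cos^2\varphi}+\cot^22\varphi .$$

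*Proof.* **Step 1: duality.** On a triangle $T=T(d,\varphi)$ put $\Phi_T=I_0(\kappa\rho)\nabla[b(\kappa R(\theta))]$ and $v=w-w_*$. Then
$$D_\kappa(T,w)=\int_T\big(|\nabla v+\Phi_T|^2+\kappa^2v^2\big).$$
On $T_0$ let $v^0=w^0-w_*$ and $F=\nabla v^0+\Phi_{T_0}$. The field $F$ is bounded, and its angular component $\rho^{-1}\partial_\theta w^0$ is nonpositive. Since $w^0$ minimizes $D_\kappa$,
$$\int_{T_0}(F\cdot\nabla f+\kappa^2v^0f)=0\tag{5}$$
for Lipschitz $f$. A cutoff at the origin extends (5) to bounded $f$ with $|\nabla f|=O(1/\rho)$. Taking $f=v^0$ gives $D_\kappa(T_0,w^0)=\int_{T_0} F\cdot\Phi_{T_0}$.

Let $A=\operatorname{diag}(\lambda_1,\lambda_2)$ and $T=AT_0=T(\lambda_1,\varphi)$. For any Lipschitz $w$ on $T$, take $f=v\circ A$ in (5). This gives
$$P_\kappa:=\int_{T_0}F\cdot A(\Phi_T\circ A)=\int_{T_0}\Big[AF\cdot\big((\nabla v+\Phi_T)\circ A\big)+\kappa^2v^0\,(v\circ A)\Big].$$
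By Cauchy–Schwarz,
$$P_\kappa^2\le\frac{\inf_w D_\kappa(T,w)}{\lambda_1\lambda_2}\int_{T_0}\big(|AF|^2+\kappa^2(v^0)^2\big).\tag{6}$$

**Step 2: log-convexity.** Write points of $T_0$ as $(x,xt)$, with $x\le1$ and $t=\tan\theta$. The formula for $b'$ gives
$$A(\Phi_T\circ A)=-\kappa^2\lambda_2^2\,h_x\big(\kappa^2(\lambda_1^2+\lambda_2^2t^2)\big)\,t\nabla t,\qquad h_x(\xi)=\frac{I_0(x\sqrt\xi)}{\xi I_1(\sqrt\xi)^2}.$$
By Lemma 5, $F\cdot\Phi_{T_0}\ge0$. Thus $\kappa^{\beta-1}F\cdot\Phi_{T_0}/(C_\beta G(\varphi_0))$ is a probability density on $(0,\infty)\times T_0$. Denote its expectation by $\mathbb E$.

Let $j_{0,n},j_{1,n}$ be the positive zeros of the ordinary Bessel functions of orders $0$ and $1$, and put $j_{1,0}=0$. The product formulas for $I_0$ and $I_1$ give
$$-(\log h_x)'(\xi)=\sum_{n\ge1}\Big(\frac2{\xi+j_{1,n-1}^2}-\frac1{\xi+j_{0,n}^2/x^2}\Big).$$
By the interlacing $j_{1,n-1}<j_{0,n}$, every term is positive and decreasing. So $\log h_x$ is decreasing and convex.

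Let $q=-\xi(\log h_x)'(\xi)>0$, evaluated at $\xi=\kappa^2(1+t^2)$, and put
$$\gamma_1=\mathbb E[q\cos^2\theta],\qquad\gamma_2=\mathbb E[q\sin^2\theta].$$
These are finite, since $q$ grows polynomially in $\kappa$ and $D_\kappa(T_0,w^0)\le\varphi_0b(\kappa)$. Also $0\le3\gamma_2\le\gamma_1$, since $\theta\le\pi/6$. The tangent line inequality for $\log h_x$ and Jensen's inequality give
$$\frac1{C_\beta G(\varphi_0)}\int_0^\infty\kappa^{\beta-1}P_\kappa\,d\kappa\ge\lambda_2^2\,e^{-\gamma_1(\lambda_1^2-1)-\gamma_2(\lambda_2^2-1)}.$$
Combine this with (6) and Cauchy–Schwarz in $\kappa$:
$$g(\varphi)\ge\frac{\lambda_1^{\beta+1}\lambda_2^5\,e^{-2\gamma_1(\lambda_1^2-1)-2\gamma_2(\lambda_2^2-1)}}{n_1\lambda_1^2+n_2\lambda_2^2+n_3}.\tag{7}$$
Here $n_1,n_2,n_3\ge0$ sum to one. They are the fractions of $G(\varphi_0)$ contributed by $F_1^2$, $F_2^2$ and $\kappa^2(v^0)^2$.

**Step 3: choice of $A$.** For $\lambda_1=\lambda_2$ the left side of (7) is $1$, and equality holds at $\lambda_1=1$. Differentiating there gives $4(\gamma_1+\gamma_2)=\beta+6-2(n_1+n_2)\le12$. Hence
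$$\gamma:=\tfrac83(\gamma_1-3\gamma_2)\in[0,8].$$

Now take $\lambda_1=\frac2{\sqrt3}\cos\varphi$ and $\lambda_2=2\sin\varphi$. Put $Z=\sin^2\varphi-\frac14$ and $n=4n_2-\frac43n_1\ge-\frac43$. The right side of (7) becomes $\lambda_1^{\beta+1}\lambda_2^5e^{\gamma Z}/(1+nZ)$.

On $[0,\pi/3]$ we have $Z\ge\frac{\sqrt3}2(\varphi-\varphi_0)$. Indeed, the right side is the tangent at $\varphi_0$, the function $Z$ is convex up to $\pi/4$ and concave afterwards, and the inequality holds at $\pi/3$. So we may take
$$L=(\beta+1)\log\lambda_1+5\log\lambda_2+\tfrac{\sqrt3}2\gamma(\varphi-\varphi_0)-\log(1+nZ).$$
With $y=n/(1+nZ)$, the last term has second derivative $y^2\sin^22\varphi-2y\cos2\varphi\ge-\cot^22\varphi$. This proves $-L''\le\Xi$. Next,
$$\sigma=5\sqrt3-\frac{\beta+1}{\sqrt3}+\frac{\sqrt3}2(\gamma-n)<16 .$$
Finally $\sigma\ge0$, because $L\le\log g\le0$ to the left of $\varphi_0$. ∎

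## 4. Proof of Proposition A

Let $p=11/(11-\beta)$. Young's inequality gives $m_er^{-\beta}\le m_e^p/p+\beta r^{-11}/11$. By Lemma 3, it therefore suffices to prove
$$\sum_em_e^p\le3N.\tag{8}$$

Write
$$\nu=\beta/6,\qquad\chi=\varphi/\varphi_0,\qquad t=5p\nu/11,$$
so that $1-t=p(1-\nu)$. The weighted AM–GM inequality gives a rule that reduces most estimates to the case $\beta=6$:
$$0\le m\le\chi^{1-\nu}M^\nu\quad\Longrightarrow\quad m^p\le(1-t)\chi+tM^{11/5}.\tag{9}$$

### 4.1 Elementary estimates

For $0<\varphi\le\varphi_0$ put $y=\varphi J'/J$ and $\tau=\beta\varphi\tan\varphi\le1.82\nu$. We claim that
$$y\ge1-\frac\tau3+\frac{\tau^2}{25}\ge0.525.\tag{10}$$
Since $\tan\theta/\theta$ increases, $\log(\cos\theta/\cos\varphi)\le(\varphi^2-\theta^2)\tan\varphi/(2\varphi)$ for $0\le\theta\le\varphi$. Hence
$$\frac1y\le\int_0^1e^{\tau(1-z^2)/2}dz=\sum_{n\ge0}\frac{\tau^n}{(2n+1)!!}.$$
The product of this series with $1-\tau/3+\tau^2/25$ has the form $1+\sum_{n\ge2}a_n\tau^n$, with $a_n>0$ for $n\ge3$. At $\tau=1.82$ the product is less than $1.899\cdot0.526<1$. It is therefore at most $1$ on $[0,1.82]$, which proves (10).

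For $\pi/12\le\varphi\le\varphi_0$ we have $\tau/\nu\in[0.42,1.82]$. On this interval $z/3-z^2/7\ge0.114$. Thus (10) gives
$$-\varphi^2(\log J)''=y^2+\tau y\ge1+\frac\tau3-\frac{\tau^2}7\ge1+0.114\nu.\tag{11}$$

Define
$$U(\varphi)=\frac1{\varphi_0}\int_0^\varphi(R_*\cos\theta)^6d\theta=\frac{144\sqrt3}{\pi^4}\Big(\frac{5\varphi}{16}+\frac{15\sin2\varphi}{64}+\frac{3\sin4\varphi}{64}+\frac{\sin6\varphi}{192}\Big).$$
We use the values
$$U(15^\circ)<0.627,\quad1.0426<U(30^\circ)<1.0427,\quad U(39^\circ)<1.1697,\quad U(90^\circ)<1.257,$$
$$(R_*\cos30^\circ)^6<0.566,\qquad0.295<(R_*\cos39^\circ)^6<0.296 .$$
Lemma 4 and Hölder's inequality give
$$m(\varphi)\le\frac{J(\varphi)}{H(\varphi_0)}\le\frac1{\varphi_0}\int_0^\varphi(R_*\cos\theta)^\beta d\theta\le\chi^{1-\nu}U(\varphi)^\nu.\tag{12}$$
Since $J(\varphi_0)/H(\varphi_0)=1+\varepsilon$, it follows that
$$\varepsilon\le0.0427\nu.\tag{13}$$
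Let $\mu=J'(\varphi_0)/H(\varphi_0)$. By (10) and Lemma 4,
$$\max\{0.525,\,1-0.61\nu\}\le\varphi_0\mu\le0.566^\nu\le1-0.434\nu.\tag{14}$$
In particular $\mu>1$. Since $0\le\varphi_0\varepsilon\sigma\le0.36\nu$, we can write
$$\varphi_0(\mu-\varepsilon\sigma)=1-\nu+\nu s\qquad\text{with}\quad0<s\le0.566.\tag{15}$$

### 4.2 A tangent line inequality

**Lemma 7.** *For $\pi/12\le\varphi\le\pi/3$,*
$$m(\varphi)^p\le1+p(\mu-\varepsilon\sigma)(\varphi-\varphi_0).$$

*Proof.* **Case $\frac12\le\chi\le1$.** We have $J/J(\varphi_0)=(m+\varepsilon g)/(1+\varepsilon)$. By AM–GM and Lemma 6,
$$\log m\le Y:=(1+\varepsilon)\log\frac J{J(\varphi_0)}-\varepsilon L.$$
As a function of $\chi$, $Y$ has value $0$ and slope $1-\nu+\nu s$ at $\chi=1$.

The function $\Xi-21/(4\varphi^2)$ is increasing, because $\csc^2z-z^{-2}$ is. Since $\Xi(\varphi_0)=89/3$, we get $\varphi^2\Xi\le5.25+2.9\chi^2$. By (11) and (13),
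$$-\chi^2Y_{\chi\chi}\ge1+0.114\nu-\varepsilon(4.25+2.9\chi^2)\ge1-\nu+\nu\big(0.93-\chi^2/8\big).$$
Put $z=1-\chi\in[0,\frac12]$ and $\Psi(z)=-z-\log(1-z)=\sum_{n\ge2}z^n/n$. Integrating twice gives $m\le\chi^{1-\nu}M^\nu$, where
$$\log M=-sz-0.93\,\Psi(z)+z^2/16 .$$

Consider the power series
$$2.046\,\Psi(z)-0.1375z^2-\Psi(5z/4).$$
Its coefficients are positive in degrees $2$ and $3$ and negative in all higher degrees. At $z=\frac12$ its value exceeds $0.395-0.035-0.356>0$. Hence it is nonnegative on $[0,\frac12]$.

Since $S:=11s/5\in(0,5/4)$, we conclude that
$$\tfrac{11}5\log M\le-Sz-\Psi(Sz)=\log(1-Sz).$$
Now (9) gives $m^p\le1-(1-t+tS)z=1-p(1-\nu+\nu s)z$, as required.

**Case $\delta:=\varphi-\varphi_0\in[0,\pi/6]$.** By (15) we may assume $m\ge1$. Write $m=m_0-\varepsilon(g-1)$, where
$$m_0=1+\mu\int_{\varphi_0}^\varphi\Big(\frac{\cos\theta}{\cos\varphi_0}\Big)^\beta d\theta .$$
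Here $g\ge1$. Also $\Xi\le35$, by convexity and its endpoint values. Using $g-1\ge\log g\ge L$, we obtain
$$m^p\le m_0^p-p\varepsilon(g-1)\le m_0^p-p\varepsilon(\sigma\delta-17.5\,\delta^2).\tag{16}$$

We have $\log m_0\le\mu\delta$ and $\log(\cos\varphi/\cos\varphi_0)\le-\delta/\sqrt3-2\delta^2/3$. By (14), $(p-1)\mu=\beta\mu/(11-6\nu)\le0.22\beta$. Therefore
$$(m_0^p)'\le p\mu\,e^{-\nu(2\delta+4\delta^2)}\le p\mu(1-1.5\delta)^\nu\le p\mu(1-1.5\nu\delta).$$
The middle inequality holds because $\Psi(1.5\delta)/\delta^2$ is increasing and is less than $3$ at $\delta=\pi/6$.

Thus $m_0^p\le1+p\mu\delta-0.75\,p\mu\nu\delta^2$. Insert this in (16) and use $17.5\,\varepsilon\le0.75\nu\le0.75\mu\nu$. ∎

### 4.3 Distorted triangles

**Lemma 8.**

*(i) $m(\varphi)^p\le(1-0.22t)\chi$ for $0<\chi\le\frac12$.*

*(ii) $m(\varphi)^p\le(1-0.22t)\chi+0.32t$ for $0<\chi<3$.*

*(iii) If $e$ is not regular, then $2m_e^p\le(1-0.22t)(\varphi+\varphi')/\varphi_0$.*

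*Proof.* By (10) with $\beta=6$, we have $\varphi U'/U>5/11$ for $\chi\le1$, so $U^{11/5}/\chi$ increases there. The listed values of $U$ give
$$\frac{U^{11/5}}\chi\le\begin{cases}0.78,&\chi\le\frac12,\\1.1,&\chi\le1,\\1.66,&\chi\le3.\end{cases}\tag{17}$$
With (9) and (12), this proves (i), and also (ii) for $\chi\le1$.

For $\chi\ge1$ we have $G\ge G(\varphi_0)$. Lemma 4 and Hölder's inequality give
$$m\le1+\frac1{\varphi_0}\int_{\varphi_0}^\varphi(R_*\cos\theta)^\beta d\theta\le\chi^{1-\nu}M^\nu,\qquad M=1+U(\varphi)-U(\varphi_0).$$
The function $M$ is increasing and concave. Its tangent at $39^\circ$ and its value at $90^\circ$ show that
$$M\le\min\{1.04+0.3(\chi-1),\ 1.22\}.$$
Since $1.04^{11/5}<1.1$ and $1.22^{11/5}<1.568$, convexity gives $M^{11/5}\le0.32+0.78\chi$ on $[1,1.6]$. The bound $M\le1.22$ extends this to $\chi\ge1.6$. Now (9) proves (ii).

For (iii), put $\chi=(\varphi+\varphi')/\varphi_0\in[0,3)$. By (12), $m_e\le(\chi/2)^{1-\nu}(U(\varphi+\varphi')/2)^\nu$. Apply (9) and (17), using $2^{-6/5}\cdot1.66<0.78$. ∎

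*Proof of (8).* Give each side of each triangle a weight: $m(\varphi)^p$ if the edge is regular, and the possibly negative number $(1-0.22t)\chi$ otherwise. By convexity or by Lemma 8(iii), the two weights of an edge sum to at least $2m_e^p$. There are $2N$ triangles, so it suffices to show that each has total weight at most $3$. Recall that its three values of $\chi$ sum to $3$.

Suppose some side is not regular or has $\chi\le\frac12$. By Lemma 8, the total weight is at most $3(1-0.22t)+2\cdot0.32t<3$.

Otherwise all three sides are regular and have $\frac12<\chi<2$. Lemma 7 applies to each, and the linear terms cancel. This proves (8) and Proposition A. ∎

## 5. Proof of Proposition B

### 5.1 Good triangles

Let $h=0.08$. Call an edge *good* if $|\log r_e|\le h$, and *bad* otherwise. Call a triangle good if all its sides are good.

Every angle of a good triangle has cosine at least $1-e^{4h}/2$, so it is less than $72^\circ$. Every altitude is at least $(e^{-2h}-e^{2h}/4)^{1/2}>0.74$.

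Let a good triangle have angles $\pi/3+\delta_i$ and opposite sides $e^{s_i}$. By the law of sines, $s_i-\log\sin(\pi/3+\delta_i)$ is independent of $i$. By concavity, the slope of $\log\sin$ between $60^\circ$ and any angle below $72^\circ$ is at least
$$\frac{15}\pi\log\frac{\sin72^\circ}{\sin60^\circ}>\frac49.$$
Since $\sum\delta_i=0$, we get $\sum\delta_is_i\ge\frac49\sum\delta_i^2$. Hence $\sum\delta_i^2\le(\frac94)^2\sum s_i^2$.

In the rest of this section, $e$ runs over the $6N$ **directed** edges modulo periods, and $\|\cdot\|$ is the $\ell^2$ norm on this set. Let $\iota$ reverse an edge, and let $\varrho$ send an edge to the next edge counterclockwise about its tail. Both maps are permutations. The triangle $T(e)$ to the left of $e$ lies between $e$ and $\varrho e$. Define:

- $s(e)=\log r_e$ if $e$ is good, and $s(e)=0$ otherwise;
- $\delta(e)=\angle(e,\varrho e)-\pi/3$ if $T(e)$ is good, and $\delta(e)=0$ otherwise;
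- $N_b$, the number of bad directed edges.

Summing over good triangles gives
$$\sum_e\delta(e)=0,\qquad\|\delta\|\le\tfrac94\|s\|.\tag{18}$$

### 5.2 Paths that imitate lattice vectors

The vectors $v=a+b\omega$ with integers $a\ge1$, $b\ge0$ represent $\Lambda\setminus0$ modulo rotation by $60^\circ$. Fix such a vector with $n=a+b\ge2$, and put $B=n(n-1)/2$.

From a directed edge $e$ with tail $x$, form the path
$$e_1=e,\qquad e_{j+1}=\varrho^{-k_j}\iota e_j\quad(1\le j<n),$$
where $k_j=2$ if $j=a$ and $k_j=3$ otherwise. In $\Lambda$ this path makes $a$ straight steps, turns left by $60^\circ$, and makes $b$ more steps. Let $y(e,v)$ be its endpoint. Each map $e\mapsto e_j$ is a permutation, so it preserves sums and norms.

Call $(e,v)$ *clean* if the triangles $T(\varrho^{-i}\iota e_j)$ are good for $i=1,2,3$ and all $j<n$. For each $j$ this is a condition on seven edges, each the image of $e$ under a fixed permutation. Hence at most $7(n-1)N_b\le7B^2N_b$ starting edges are not clean.

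Let $E$ and $E^+$ be the vectors of $e$ and $\varrho e$, and put $P(e,v)=aE+bE^+$. Call $(e,v)$ *accurate* if it is clean and
$$|y(e,v)-x-P(e,v)|<0.37 .$$

**Lemma 9.** *Fix $x$. As $(e,v)$ ranges over the accurate pairs with tail $x$, the points $y(e,v)$ are distinct. None equals $x$, and none is joined to $x$ by a Delaunay edge shorter than $1.4$.*

*Proof.* For a clean pair, $T(e)$ is good. So $P(e,v)$ is at distance more than $0.74$ from the line $\mathbb RE^+$, and also from the line $\mathbb RE$ if $b\ge1$. Likewise, two points $P$ with the same $e$ and different $v$ are more than $0.74$ apart.

For different $e$, the half-open cones $\{aE+bE^+:a>0,\ b\ge0\}$ are disjoint. Given $P,P'$ in different cones, label them so that the counterclockwise angle from $P$ to $P'$ is at most $\pi$. The segment $[P,P']$ then meets the line $\mathbb RE^+$ belonging to $P$, so again $|P-P'|>0.74$. Thus the endpoints are distinct and differ from $x$.

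If $b\ge1$, then $y-x$ lies in the open cone between $E$ and $E^+$, which contains no Delaunay edge from $x$. If $b=0$, then $|y-x|\ge2e^{-h}-0.37>1.4$. ∎

Put $\lambda=|y(e,v)-x|/|v|$. Let $q(e,v)=(\lambda^{-\alpha}-1)/\alpha$ if $(e,v)$ is accurate, and $q(e,v)=-1/\alpha$ otherwise.

**Lemma 10.** $\displaystyle\sum_eq(e,v)\ge-\sum_es(e)-B^2\Big(100\|s\|^2+\frac78N_b\Big).$

*Proof.* For every $e$, clean or not, define $s_j=s(e_j)$ and
$$\psi_1=0,\qquad\psi_{j+1}=\psi_j-\sum_{i=1}^{k_j}\delta(\varrho^{-i}\iota e_j).$$
By (18), $\sum_e\psi_j=0$ and $\|\psi_k-\psi_j\|\le\frac{27}4|k-j|\,\|s\|$.

Let $v_j=1$ for $j\le a$ and $v_j=\omega$ for $j>a$. For a clean pair, rotate the plane so that $E>0$. The vector of $e_j$ is then $E_j=v_j\exp(s_j+i\psi_j)$, and $E^+=\omega\exp(s(\varrho e)+i\delta(e))$.

*Counting inaccurate pairs.* We have
$$y-x-P=\sum_{j\le a}(E_j-E)+\sum_{j>a}(E_j-E^+).$$
The first term vanishes. In the $j$-th term, the difference of the two arguments is a signed sum of $3(j-1)$ values of $\delta$. The exponential is $e^h$-Lipschitz on $\{\operatorname{Re}z\le h\}$. So the norm of the $j$-th term over clean pairs is at most
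$$e^h\sqrt{4+(27/4)^2}\,(j-1)\|s\|\le7.63\,(j-1)\|s\|.$$
Since $(7.63/0.37)^2<426$, Chebyshev's inequality gives
$$\#\{e:(e,v)\text{ is not accurate}\}\le B^2\big(426\|s\|^2+7N_b\big).\tag{19}$$

*The linear term.* Put $z_{jk}=s_j+s_k+i(\psi_k-\psi_j)$ and
$$\ell=\frac1{2|v|^2}\sum_{j,k}\operatorname{Re}(\bar v_jv_kz_{jk})=\sum_jc_js_j-\frac{\sqrt3}{2|v|^2}\sum_{j\le a<k}(\psi_k-\psi_j).$$
The constants $c_j$ are nonnegative and sum to one. Hence $\sum_e\ell=\sum_es(e)$.

Each $\psi_k-\psi_j$ in the last sum contains at most $3n-4\le2B$ values of $\delta$, and the sum has $ab\le|v|^2/3$ terms. Therefore
$$\|\ell\|\le\Big(1+\frac{\sqrt3}6\cdot\frac94\cdot2B\Big)\|s\|\le2.3B\|s\|.$$

*Accurate pairs.* Here $|v|^2\lambda^2=\sum_{j,k}\operatorname{Re}(\bar v_jv_k\exp z_{jk})$. By Taylor's formula,
$$q\ge-\log\lambda\ge-\frac{\lambda^2-1}2\ge-\ell-\frac{e^{2h}}{4|v|^2}\sum_{j,k}|z_{jk}|^2.$$
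Use $|v|^2\ge3n^2/4$ and $\sum_{j,k}(j-k)^2=n^2(n^2-1)/6$. The sum over $e$ of the remainder term is then at most
$$\tfrac13e^{2h}\big(4+7.6(n^2-1)\big)\|s\|^2\le11B^2\|s\|^2.$$

*Other pairs.* Here $q\ge-\frac1{12}\ge-\ell-\frac18-6\ell^2$, since the difference of the last two expressions is $6(\ell+\frac1{12})^2$.

Sum over $e$ and use (19). The lemma follows from $426/8+6\cdot2.3^2+11<100$. ∎

### 5.3 Summation

The weights $\pi_v=|v|^{-\alpha}/\zeta_\alpha$, including the one for $v=1$, sum to one. There are $n$ vectors with $a+b=n$, so
$$\sum_{v\ne1}\pi_vB^2\le(3^{-6}+4^{-6})+9(2\cdot7^{-6}+9^{-6})+\frac14\Big(\frac43\Big)^6\sum_{n\ge4}n^{-7}<0.0019 .$$
In particular $1-\pi_1<0.0019$.

Put $f(r)=(r^{-12}\mathbf 1_{r<1.4}-1)/12$. The same expression with $\alpha$ in place of $12$ is at least $f(r)$. By Lemma 9, we may keep in $2S_\alpha$ only the Delaunay edges shorter than $1.4$ and the accurate pairs, with no double counting. Lemma 10 then gives
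$$\frac2\alpha\Big(\frac{S_\alpha}{\zeta_\alpha}-3N\Big)\ge\sum_e\Big[\pi_1f(r_e)-(1-\pi_1)s(e)-0.19\,s(e)^2-0.00167\cdot\mathbf 1_{e\text{ bad}}\Big].$$

Write $z=\log r_e$ and $f_k(z)=(e^{-kz}-1)/k$. It remains to show that each bracket is at least $f_{11}(z)+10^{-4}\min\{1,z^2\}$. Let
$$d(z)=f_{12}(z)-f_{11}(z)=z^2\int_0^1\!\!\int_{11}^{12}y\,e^{-kyz}\,dk\,dy .$$
The function $d(z)/z^2$ is decreasing, $d$ is increasing for $z>0$, and $d(h)>0.00177$.

- **If $|z|\le h$,** then $d\ge0.27z^2$ and $0\le f_{12}+z\le6e^{12h}z^2\le16z^2$. The bracket minus $f_{11}$ equals $d-(1-\pi_1)(f_{12}+z)-0.19z^2$, which is at least $0.04z^2$.
- **If $z>h$,** then $\pi_1f\ge f$. For $r_e<1.4$ we have $f-f_{11}=d>0.00177$. For $r_e\ge1.4$ we have $f-f_{11}\ge\frac1{132}-\frac{1.4^{-11}}{11}>0.005$. Subtracting $0.00167$ leaves at least $10^{-4}$.
- **If $z<-h$,** then $\pi_1f-f_{11}\ge0.998f_{12}-f_{11}$. This expression increases with $|z|$ and exceeds $0.005$ at $z=-h$.

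Each edge has been counted twice, so Proposition B follows. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Let $X$ have $N$ points and put $\Delta=E(X)-Ne_*$. Repeat $X$ periodically with a very large square period. Since $V<0$ at large distances, the energy per period is at most $E(X)$. Theorem 1 gives $\Delta\ge0$. It also shows that, for $0<\eta'\le1$,
$$\#\{e:|\log r_e|>\eta'\}\le10^4\Delta/\eta'^2,\tag{20}$$
where edges are counted per period.

**(a)** Let $n$ be the number of bad edges. At least $2N-2n$ triangles are good, and each good triangle has all its vertices in one copy of $X$. In each copy, their union has area at least $c(N-n)$ and perimeter at most $Cn$. The isoperimetric inequality gives $N\le n+Cn^2$. By (20), $\Delta\ge c\sqrt N$.

For the upper bound, take the $N$ points of $\Lambda$ nearest the origin. A point at distance $d$ from the bounding circle loses $O((1+d)^{2-\beta})$ of binding energy relative to $\Lambda$. Hence
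$$E_N-Ne_*\le C\sqrt N\sum_{1\le j\le C\sqrt N}j^{2-\beta}.$$
This is $o(N)$ for $\beta>2$ and $O(\sqrt N)$ for $\beta>3$.

**(b)** Call a vertex *perfect* if all sides of all incident triangles satisfy $|\log r_e|\le\eta'$. Take $\eta'$ so small that the angles of such triangles lie strictly between $2\pi/7$ and $2\pi/5$. Then a perfect vertex has degree six, and every vertex has at most six perfect neighbours.

Each edge counted in (20) makes at most four vertices imperfect. By following shortest paths from the imperfect vertices, we see that at most $4\cdot7^k\cdot10^4\Delta/\eta'^2$ vertices per period lie within graph distance $k$ of an imperfect vertex.

We claim that every other vertex $x$ is $(R,\eta)$-crystalline, provided $k$ is large and $\eta'$ is small in terms of $R$ and $\eta$ only. If not, take a sequence of counterexamples with $k\to\infty$ and $\eta'\to0$. Translate $x$ to $0$ and rotate one of its edges onto the positive real axis.

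A triangle adjacent to a given triangle is determined by its side lengths. By induction, every $v\in\Lambda$ is therefore the limit of a vertex whose six triangles converge to the six triangles of $\Lambda$ at $v$. The interior of such a hexagon contains no other particle. Far enough along the sequence, the open hexagons with $|v|<R+1$ cover $B_R$. Thus $x$ is eventually $(R,\eta)$-crystalline, a contradiction.

Finally, the period may be taken so large that the other copies of $X$ play no role in the definition of a crystalline point. This proves (b). ∎
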